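\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newcounter{sect}
\renewcommand{\theequation}{\arabic{sect}.\arabic{equation}}
\newcommand{\sect}[1]{\stepcounter{sect}\setcounter{equation}{0}%
\par\bigskip\begin{center}{\sc \arabic{sect}. #1}\end{center}\nopagebreak}
\newcommand{\head}[1]{\par\medskip{\sc #1.}\ }
\newcommand{\pf}{\par\smallskip\noindent{\it Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ro}[2]{|#1\rangle\langle #2|}

\begin{document}
\begin{center}
{\bf ABSENCE OF SINGULAR CONTINUOUS SPECTRUM\\
FOR MIXTURES OF TENSOR AND FREE INDEPENDENCE\\
AND FOR SURFACE GROUPS}
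\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Attach to each vertex of a finite graph a random variable with finitely many values,
so that neighbours are tensor independent and the other pairs are free.
We prove that if every 4-cycle of the graph spans a clique, then the law of every
self-adjoint matrix polynomial in these variables has no singular continuous part.
The hexagon gives the following consequence. Every non-scalar self-adjoint element of the
group algebra of a closed orientable surface of genus at least two has purely absolutely
continuous spectrum. Likewise, every finite-range periodic self-adjoint operator on a
cocompact tessellation of the hyperbolic plane has absolutely continuous spectrum apart from
finitely many eigenvalues. The proof shows that certain operator series attached to a
singular spectral value have finite rank, and that this forces the value to be algebraic.
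\end{abstract}

\sect{Introduction}

The program of Lenczewski [L1, L2] is to treat the independences of quantum probability
in a single framework, that of tensor products. In [L2] free random variables are realized
as densely defined series $\sum_k X(k)\overline{\otimes}p_k$, in which the projections $p_k$
carry the information about freeness. It is then natural to let both independences occur in
one family. Such families were introduced by M{\l}otkowski [M], see also [SW, CF].
The variables $X_v$ are indexed by the vertices of a graph $\Lambda$. Neighbours are
tensor independent, the other pairs are free, and we call the family
{\it $\Lambda$-independent}.

The purpose of a notion of independence is to determine the law of a function of the variables.
Let $T$ be a self-adjoint matrix whose entries are polynomials in the $X_v$, and let $\mu$
be its law. The rules of independence give the moments of $\mu$. It is much harder to find
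its Lebesgue decomposition
$$
\mu=\mu_{\rm pp}+\mu_{\rm ac}+\mu_{\rm sc}.
$$

Suppose that each $X_v$ takes finitely many values. If $\Lambda$ is complete, then $\mu$ is
finitely supported. If $\Lambda$ has no edges, then the Cauchy transform of $\mu$ is algebraic,
and hence $\mu_{\rm sc}=0$. This goes back to work on free groups and their relatives [Ao, W];
see [SS, An2] for polynomials in free variables and [ABS] for periodic operators on trees.
These proofs use the tree structure of a free product, which gives a finite closed system of
equations for the resolvent. For sums of two free variables with arbitrary laws, the
Lebesgue decomposition was found by Belinschi [Be].

The tree structure is lost when $\Lambda$ is a cycle of length at least five.
For instance, six symmetric Bernoulli variables on a hexagon generate the reflection group
of a right-angled hexagon in the hyperbolic plane. This group contains the fundamental group
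$$
\Gamma_g=\langle a_1,b_1,\ldots,a_g,b_g \mid [a_1,b_1]\cdots[a_g,b_g]=1\rangle
$$
of every closed orientable surface of genus $g\geq2$. We know of no earlier proof that
$\mu_{\rm sc}=0$ even for the simple random walk on $\Gamma_2$ with these generators.
Absolute continuity of the spectrum of a Cayley graph is, for example, a hypothesis of the
quantum mixing theorems of Bordenave, Letrouit and Sabri [BLS], who verify it for particular
operators on free products and on some right-angled Coxeter groups.

We consider graphs with the property
\begin{equation}\label{star}
\mbox{\it the vertices of every cycle of length four are pairwise adjacent.}
\end{equation}
This class contains the complete graphs, the graphs without edges, and all graphs without
4-cycles. Our main result, Theorem 5.2, states that under (\ref{star})
$$
\mu_{\rm sc}=0
$$
for every self-adjoint matrix polynomial in $\Lambda$-independent variables with finitely many
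values, whatever the probabilities of these values. It follows that
{\it every non-scalar self-adjoint element of $\C\Gamma_g$ has purely absolutely continuous
spectrum} (Theorem 6.1). We make no claim about variables with infinitely many values or about
graphs which violate (\ref{star}).

The proof does not compute a resolvent. To almost every spectral value $\lambda$ we attach a
generalized eigenvector, a finite rank operator $K_v$ for each vertex, and series
\begin{equation}\label{series}
\sum_b b^*K_v b ,
\end{equation}
where $b$ runs over certain words in the neighbours of $v$. Like the series of [L2], they are
defined only on a subspace. In the hyperbolic plane, (\ref{series}) is the flux of the
eigenvector through a geodesic or a geodesic ray. If $\lambda$ belongs to the singular spectrum,
the total flux out of each half-plane and each quadrant vanishes. The series for two crossing
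rays then agree up to sign, while their ranges lie in two subspaces whose intersection is
finite-dimensional. So they have finite rank. This allows us to differentiate the eigenvalue
equation with respect to an abstract derivation of the field $\C$, and to conclude that
$\lambda$ belongs to a fixed countable field.

Several ingredients have precedents. The use of commutators to control singular spectrum is due to
Putnam and Kato [P], and was brought to noncommutative polynomials by Charlesworth and
Shlyakhtenko [CS]. Projections onto half-trees were used for eigenvalue problems by Linnell [Li].
For true eigenvectors, operators like $K_v$ appear in the work of Mai, Speicher and Yin [MSY].
Proposition 2.4(ii) is close in spirit to an argument of Ozawa [O] for free products.
The linearization is that of Anderson [An1], and the last step is modelled on the algebraic
proof of Sard's theorem.

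Section 2 contains the combinatorics of words and its consequences for representations.
In Section 3 we show that the flux vanishes on the singular spectrum, and in Section 4 that the
series (\ref{series}) then have finite rank. The main theorem is proved in Section 5 and
applied to surface groups in Section 6.

\sect{Words and projections}

Here we introduce two families of projections on the space of words.
Throughout, $\Lambda$ is a finite simple graph with vertex set $V$ which satisfies (\ref{star}),
and $\lk(v)$ is the set of neighbours of $v$. A {\it clique} is a set of pairwise adjacent vertices.
Inner products are linear in the first variable, and $\ro{\alpha}{\beta}$ is the operator
$\xi\mapsto\ip{\xi}{\beta}\alpha$.

By (\ref{star}), the common neighbours of two distinct vertices form a clique.
Hence every edge lies in exactly one maximal clique. Moreover, the sets $C\setminus\{v\}$, where $C$
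runs over the maximal cliques containing $v$, partition $\lk(v)$, and no edge joins two of them.

\head{Definition 2.1}
Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$, generated by
self-adjoint elements $X_v$, $v\in V$, with finite spectra. Let $A_v$ be the linear span of the
spectral projections $e_{v,1},e_{v,2},\ldots$ of $X_v$. A product $a_1\cdots a_m$, where $m\geq1$ and
$a_j\in A_{v_j}\cap\ker\tau$, is {\it reduced} if between any two factors with the same index $v$
there is one whose index is outside $\lk(v)\cup\{v\}$. The $X_v$ are
{\it $\Lambda$-independent} if neighbours commute and $\tau$ vanishes on all reduced products.
\medskip

Such families exist for all prescribed laws of the $X_v$, and their joint distribution is unique
[M, SW, CF]. We fix one. Let $\A$ be the unital algebra generated by the $X_v$, and let $\B_v$ be
the unital subalgebra generated by the $X_u$ with $u\in\lk(v)$. Thus $\B_v$ commutes with $A_v$.

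We recall the standard description of $L^2(M)$ [CF]. Choose an orthonormal basis $\E_v$ of $A_v$
which contains $1$, and call its other elements {\it letters of type $v$}. A {\it word} is either $1$
or a reduced product of letters, taken up to interchanges of consecutive letters of adjacent types.
The words form an orthonormal basis of $L^2(M)$. The words whose types lie in $\lk(v)$ form an
orthonormal basis $\W_v$ of $L^2(\B_v)$.

The letters of a word $a_1\cdots a_m$ are partially ordered by the transitive closure of the relation
`$i<j$ and the types of $a_i,a_j$ are not adjacent'. Incomparable letters have adjacent types.
The minimal letters are those which can be moved to the beginning, and the maximal letters are
those which can be moved to the end. Initial segments of this order, and differences of initial
segments, are again words.

A {\it $v$-family} is a set $\{ax:a\in\E_v\}$, where $x$ is a word with no minimal letter of type $v$.
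The $v$-families partition the set of words, and left multiplication by $A_v$ preserves the span of
each of them.

The first family of projections looks at the end of a word. For a nonempty clique $C$, let $Y_C$
be the projection onto the closed span of the words with no maximal letter of type in $C$.
For $v\in C$, let $\W_{C,v}$ be the set of such words which belong to $\W_v$, and let $p_{C,v}$
be the projection onto its closed span. Note that $\W_{\{v\},v}=\W_v$.

\head{Lemma 2.2}
{\it Let $a\in A_v$. Then $[Y_C,a]=0$ if $v\notin C$, and $[Y_C,a]=[p_{C,v},a]$ if $v\in C$.}
\pf
Consider the $v$-family of $x$ and a letter $a'$ of type $v$. The maximal letters of $a'x$ are those
of $x$, together with $a'$ in the case $x\in\W_v$. Hence $Y_C$ is a scalar on the span of this
family, unless $v\in C$ and $x\in\W_{C,v}$. In that case it is the projection onto $\C x$.
Thus $Y_C$, if $v\notin C$, and $Y_C-p_{C,v}$, if $v\in C$, are scalars on the span of every
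$v$-family.\eop

The second family looks at the beginning of a word. The {\it $v$-prefix} of a word is its largest
initial segment with types in $\lk(v)$. Splitting off the $v$-prefix gives a decomposition
\begin{equation}\label{tensor}
L^2(M)=L^2(\B_v)\otimes \mathcal{R}_v
\end{equation}
in which $\B_v$ acts on the first factor. Let $\Pi_v^r$ be the projection onto the closed span of the
words whose $v$-prefix has length at most $r$. In (\ref{tensor}) it has the form $q_r\otimes1$,
where $q_r$ has finite rank.

\head{Lemma 2.3}
{\it If $u\neq v$ and $m\in\A$, then $(1-\Pi_v^r)\,m\,(1-\Pi_u^r)=0$ for all large $r$.}
\pf
We may assume that $m$ is a product of $\ell\geq0$ letters. Let $\omega$ be the largest size of a
clique, and let $r\geq\ell+2\omega$. Suppose that a word $x$ has a $u$-prefix $I$ of length
greater than $r$, and that a word $x'$ occurring in $mx$ has a $v$-prefix $I'$ of length greater
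than $r$.

Multiplication by a letter adds, removes or changes at most one minimal letter. Hence $x$ and $x'$
have a common final segment $z$, obtained from each of them by deleting at most $\ell$ letters.
The sets $J=I\cap z$ and $J'=I'\cap z$ are initial segments of $z$ with more than $2\omega$
letters each.

A word whose types lie in a clique has at most $\omega$ letters. This applies to $J\cap J'$, whose
types lie in $\lk(u)\cap\lk(v)$. Therefore each of the words $J\setminus J'$ and $J'\setminus J$
has more than $\omega$ letters, and so contains two letters of distinct nonadjacent types.
Since $J$ and $J'$ are initial segments, no letter of $J\setminus J'$ is comparable with a letter
of $J'\setminus J$. The four types thus form a 4-cycle which is not a clique, contrary to
(\ref{star}).\eop

By a {\it representation} we mean a unital $*$-representation of the norm closure
$\overline{\A}$ of $\A$ in $M$. We write $a\xi$ for the action of $a$ on a vector $\xi$.
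A representation is {\it regular at $v$} if its restriction to $\B_v$ is contained in a multiple
of $L^2(\B_v)$.

\head{Proposition 2.4}
{\it Let $H$ be a representation.}

(i) {\it For each $v$, let $P_v$ be the projection onto the closed $\B_v$-invariant subspace
generated by a finite subset of $H$. Then $P_uP_v$ is compact for $u\neq v$.}

(ii) {\it $H$ is an orthogonal sum of finitely many subrepresentations, each of which is regular
at all vertices but at most one.}
\pf
There is a representation of the $C^*$-algebra $B(L^2(M))$ on a Hilbert space
$\widetilde H\supset H$ whose restriction to $\overline{\A}$ contains $H$ [D, 2.10.2].
Thus the projections $\Pi^r_v$ act on $\widetilde H$, and they still satisfy Lemma 2.3.

Let $\mathcal{K}_v$ be the algebra of operators $c\otimes1$ in (\ref{tensor}) with $c$ compact, and
let $G_v$ be the projection onto the closed span of $\mathcal{K}_v\widetilde H$. It commutes
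with $\B_v$. Every nondegenerate representation of the compact operators is a multiple of the
identity representation. Hence $G_v\widetilde H=L^2(\B_v)\otimes H'$, with $\B_v$ acting on the
first factor. The projection $\Pi_v^r$ acts as $q_r\otimes1$ on this subspace and as zero on its
complement.

(i) The space $G_vP_vH$ is contained in a finitely generated $\B_v$-submodule of
$L^2(\B_v)\otimes H'$. Let $p$ be the projection onto this submodule. Its von Neumann dimension
is finite and equals $\Tr((q_0\otimes1)p(q_0\otimes1))$. So $(q_0\otimes1)p$ is Hilbert--Schmidt.
Since $q_r$ is a finite sum of operators $bq_0b^*$ with $b\in\W_v$, and $p$ commutes with $\B_v$,
the operator $(q_r\otimes1)p$ is Hilbert--Schmidt too. Thus $\Pi_v^rP_v$ is compact.
By Lemma 2.3 with $m=1$, for large $r$ we have
$$
P_uP_v=(P_u\Pi_u^r)P_v+P_u(1-\Pi_u^r)(\Pi_v^rP_v),
$$
and both terms are compact.

(ii) As a $\B_v$-module, $H=S_v\oplus S_v^\perp$, where $S_v$ is disjoint from $L^2(\B_v)$ and
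$S_v^\perp$ is contained in a multiple of $L^2(\B_v)$. Since $G_v$ is an intertwiner, $G_vS_v=0$.
Hence $\Pi_v^rS_v=0$ for all $r$, and Lemma 2.3 gives $\A S_u\perp S_v$ for $u\neq v$.
The subrepresentations generated by the $S_u$ are therefore mutually orthogonal, and the one
generated by $S_u$ is regular at every $v\neq u$. The complement of their sum is regular at all
vertices.\eop

\sect{Flux of generalized eigenvectors}

We now fix $T=T^*\in M_n(\A)$ and attach an eigenvector to almost every point of its singular
spectrum. Let $\mu$ be the law of $T$ with respect to ${\rm tr}_n\otimes\tau$, and put
$\mu_{\rm s}=\mu_{\rm pp}+\mu_{\rm sc}$.

\head{Lemma 3.1}
{\it There are $N\geq n$, self-adjoint matrices $L_v\in M_N(A_v)$ and a matrix $U\in M_{N,n}(\A)$
such that $L=\sum_vL_v$ satisfies
\begin{equation}\label{lin}
LU=\iota T,\qquad \iota^*U=1_n ,
\end{equation}
where $\iota:\C^n\to\C^N$ is the inclusion of the first $n$ coordinates.}
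\pf
Call a matrix linear if its entries lie in $\sum_vA_v$. A product $R_1\cdots R_m$ of linear matrices
is the upper right block of the inverse of the unipotent block matrix with $-R_1,\ldots,-R_m$
just above the diagonal. Taking direct sums, we can write $T/2=\beta^*G^{-1}\gamma$, where
$\beta,\gamma$ are scalar matrices and $G$ is linear and invertible over $\A$. Put
$$
L=\begin{pmatrix}0&\gamma^*&\beta^*\\ \gamma&0&-G\\ \beta&-G^*&0\end{pmatrix},\qquad
U=\begin{pmatrix}1_n\\ (G^*)^{-1}\beta\\ G^{-1}\gamma\end{pmatrix}.
$$
Then (\ref{lin}) holds. Since $L$ is linear and self-adjoint, it splits as required.\eop

We write $E=\iota\iota^*$ and $L_v=\sum_i\alpha_{v,i}\otimes e_{v,i}$ with $\alpha_{v,i}\in M_N(\C)$.

\head{Definition 3.2}
Let $H$ be a representation and $\lambda\in\mathbb{R}$. A {\it $\lambda$-eigenvector} is a vector
$w=(w_1,\ldots,w_N)\in H^N$ with $Lw=\lambda Ew$ and $Ew\neq0$. We associate with it the finite
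rank operators
$$
K_v=\sum_{j=1}^N\Big(\ro{(L_vw)_j}{w_j}-\ro{w_j}{(L_vw)_j}\Big)
$$
and the subspaces
$$
\D_v=\{\xi\in H:\|g_v(\xi)\|_{\ell^2}<\infty\},\qquad
g_v(\xi)=\big(\ip{b\xi}{e_{v,i}w_j}\big)_{b\in\W_v,\,i,\,j}.
$$
For a clique $C$ containing $v$ and for $\xi,\xi'\in\D_v$ we put
$$
F_{C,v}(\xi,\xi')=\sum_{b\in\W_{C,v}}\ip{K_vb\xi}{b\xi'} .
$$
We say that $w$ {\it has no flux} if, for every nonempty clique $C$,
\begin{equation}\label{flux}
\sum_{v\in C}F_{C,v}(\xi,\xi')=0\qquad\mbox{for all }\ \xi,\xi'\in\D_C:=\bigcap_{v\in C}\D_v .
\end{equation}

The vectors $w_j$ and $(L_vw)_j$ are linear combinations of the $e_{v,i}w_k$. So the series
$F_{C,v}$ converges absolutely, and it is a bounded sesquilinear form in $g_v(\xi)$ and $g_v(\xi')$.
Since $Lw=\lambda Ew$ and $K_v=\sum_{j,k}[(L_v)_{jk},\ro{w_k}{w_j}]$, we also have
\begin{equation}\label{cycle}
\sum_vK_v=0,\qquad e_{v,i}K_ve_{v,i}=0 .
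\end{equation}

\head{Theorem 3.3}
{\it For $\mu_{\rm s}$-almost every $\lambda$ there is a representation, regular at all vertices but
at most one, which has a $\lambda$-eigenvector with no flux.}
\pf
{\it Step 1.}
Let $\mathcal{H}$ be the Hilbert space of rows of length $n$ with entries in $L^2(M)$.
The algebra $\overline{\A}$ acts on it from the left, and $T$ acts on it from the right as a
self-adjoint operator with scalar spectral measure $\mu$. These actions commute, so
$$
\mathcal{H}=\int^\oplus H_\lambda\,d\mu(\lambda),
$$
where each $H_\lambda$ is a representation and $T$ acts as multiplication by $\lambda$ [D, 8.3].
Let $w_j(\lambda)$ be the components of the $j$-th row $U_j\in\mathcal{H}$ of $U$.
By (\ref{lin}), $Lw(\lambda)=\lambda Ew(\lambda)$ almost everywhere. The first $n$ rows of $U$ are
those of the identity matrix, so the definition of $\mu$ gives $\|Ew(\lambda)\|^2=n$ almost
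everywhere. Thus $w(\lambda)$ is a $\lambda$-eigenvector.

{\it Step 2.}
Fix a nonempty clique $C$. Let $\xi,\xi'$ be measurable sections such that
$\|\xi_\lambda\|$, $\|\xi'_\lambda\|$, $\|g_v(\xi_\lambda)\|$ and $\|g_v(\xi'_\lambda)\|$, $v\in C$,
are bounded in $\lambda$. For $I=(\lambda_0-\varepsilon,\lambda_0+\varepsilon)$ let
$x,x'\in L^2(M)^n$ be the columns adjoint to the rows $1_I\xi$ and $1_I\xi'$.
Put $y=Ux$ and $y'=Ux'$, and let $Y_C$ act on columns entrywise. By (\ref{lin}),
\begin{align*}
\ip{[Y_C,L]y}{y'}&=\ip{Y_CLy}{y'}-\ip{Y_Cy}{Ly'}\\
&=\ip{Y_C(T-\lambda_0)x}{x'}-\ip{Y_Cx}{(T-\lambda_0)x'} .
\end{align*}
Since $\|x\|^2$ and $\|x'\|^2$ are $O(\mu(I))$, this gives
\begin{equation}\label{small}
\ip{[Y_C,L]y}{y'}=O(\varepsilon\,\mu(I)).
\end{equation}
On the other hand, Lemma 2.2 shows that the left side of (\ref{small}) equals
\begin{equation}\label{big}
\sum_{v\in C}\ \sum_{b\in\W_{C,v}}\ \sum_j
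\Big(\ip{(L_vy)_j}{b}\ip{b}{y'_j}-\ip{y_j}{b}\ip{b}{(L_vy')_j}\Big).
\end{equation}
For $a,b\in\A$ we have
$$
\ip{ay_j}{b}=\tau(b^*aU_jx)=\int_I\ip{aw_j(\lambda)}{b\xi_\lambda}\,d\mu(\lambda),
$$
and similarly for $y'$. Hence the $v$-th term of (\ref{big}) is a fixed bounded sesquilinear form
evaluated at $\int_Ig_v(\xi'_\lambda)\,d\mu$ and $\int_Ig_v(\xi_\lambda)\,d\mu$.

Divide by $\mu(I)^2$ and let $\varepsilon\to0$. By the Lebesgue--Besicovitch differentiation theorem
for bounded $\ell^2$-valued functions, the quotient tends to
$\sum_{v\in C}F_{C,v}(\xi'_{\lambda_0},\xi_{\lambda_0})$ for $\mu$-almost every $\lambda_0$.
For $\mu_{\rm s}$-almost every $\lambda_0$ we also have $\varepsilon/\mu(I)\to0$, because
$\mu_{\rm s}$ is singular. For these $\lambda_0$ the limit is zero by (\ref{small}).

{\it Step 3.}
In each fibre, the graph of the map $(g_v)_{v\in C}$ on $\D_C$ is the orthogonal complement of the
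countably many vectors $(b^*e_{v,i}w_j(\lambda),-\delta_{v,b,i,j})$, where the $\delta$'s form the
standard basis of the target space. These vectors are measurable in $\lambda$, so the graphs form a
measurable field of closed subspaces. Hence there are countably many sections as in Step 2 whose
values are total in $\D_C$ for the graph norm, for almost every $\lambda$. The forms $F_{C,v}$ are
continuous in this norm, and there are finitely many cliques. Thus $w(\lambda)$ has no flux for
$\mu_{\rm s}$-almost every $\lambda$.

Finally, decompose $H_\lambda$ as in Proposition 2.4(ii). The projection $w'$ of $w(\lambda)$ onto
one of the summands satisfies $Ew'\neq0$. For vectors in this summand, $g_v$ and $F_{C,v}$ are the
same for $w'$ as for $w(\lambda)$. So $w'$ is a $\lambda$-eigenvector with no flux.\eop

\sect{Reduction to finite rank}

We next show that the series $F_{C,v}$ of an eigenvector with no flux are given by operators of
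finite rank. We use the following elementary fact: a dense linear subspace of a Hilbert space has
dense intersection with every nonempty closed affine subspace of finite codimension.

\head{Theorem 4.1}
{\it Let $H$ be a representation which is regular at every vertex other than $v_0$, and let $w$ be
a $\lambda$-eigenvector with no flux. Then there are bounded finite rank operators $\eta_{C,v}$ on
$H$, indexed by the maximal cliques $C$ and the vertices $v\in C$, such that}
\begin{align}
\sum_{C\ni v}\eta_{C,v}&=K_v &&\mbox{\it for every }v,\label{e1}\\
\sum_{v\in C}\eta_{C,v}&=0 &&\mbox{\it for every }C,\label{e2}\\
e_{v,i}\,\eta_{C,v}\,e_{v,i}&=0 &&\mbox{\it for all }C,v,i.\label{e3}
\end{align}
\pf
{\it Step 1.}
Let $v\neq v_0$. The vectors $\xi$ which satisfy $\|m\xi\|\leq c_\xi\|m\|_2$ for all $m\in\B_v$
are dense in any multiple of $L^2(\B_v)$ and in any of its submodules. They belong to $\D_v$, so
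$\D_v$ is dense in $H$. It is invariant under $A_v$, which commutes with $\W_v$. It is also
invariant under $\B_v$, since right multiplication by $\B_v$ is bounded on $L^2(\B_v)$.

Let $H_v$ be the closed span of the vectors $me_{v,i}w_j$ with $m\in\B_v$, and let $P_v$ be the
projection onto it. Then $g_v$ vanishes on $H_v^\perp$. Consequently $\xi\in\D_v$ if and only if
$P_v\xi\in\D_v$, the space $\D_v\cap H_v$ is dense in $H_v$, and
$F_{C,v}(\xi,\xi')=F_{C,v}(P_v\xi,P_v\xi')$.

The types of the maximal letters of a word in $\W_v\setminus\{1\}$ form a nonempty clique in
$\lk(v)$, which lies in exactly one maximal clique $C\ni v$. Hence the sets
$\W_v\setminus\W_{C,v}$ partition $\W_v\setminus\{1\}$. By (\ref{flux}) for the clique $\{v\}$,
the sum of $\ip{K_vb\xi}{b\xi'}$ over all of $\W_v$ is zero. Its part over $\W_v\setminus\W_{C,v}$
is therefore $-F_{C,v}(\xi,\xi')$, and we obtain
\begin{equation}\label{sumF}
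\ip{K_v\xi}{\xi'}=\sum_{C\ni v\ {\rm maximal}}F_{C,v}(\xi,\xi'),\qquad \xi,\xi'\in\D_v .
\end{equation}

{\it Step 2.}
Let $C$ be a nonempty clique which does not contain $v_0$. Consider
$$
J:H\to\bigoplus_{u\in C}H_u,\qquad J\xi=(P_u\xi)_{u\in C}.
$$
By Proposition 2.4(i), $JJ^*-1$ is compact. So the range of $J$ is closed, and its orthogonal
complement $\mathcal{N}$ is finite-dimensional. We have $\D_C=J^{-1}(\bigoplus_u(\D_u\cap H_u))$.
By the elementary fact above and the open mapping theorem, $\D_C$ is dense in $H$.

Fix $v\in C$, and let $\mathcal{N}_v\subset H_v$ be the image of $\mathcal{N}$ under the $v$-th
coordinate projection. Take $\alpha,\alpha'\in\D_v\cap H_v$ with $\alpha\perp\mathcal{N}_v$.
The vector with $v$-th coordinate $\alpha$ and all other coordinates zero is orthogonal to
$\mathcal{N}$. Hence there is $\xi\in\D_C$ with $P_v\xi=\alpha$ and $P_u\xi=0$ for
$u\in C\setminus\{v\}$.

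There is also $\xi'\in\D_C$ with $P_v\xi'=\alpha'$. Indeed, the tuples $(\alpha_u)_{u\neq v}$ which
complete $\alpha'$ to an element of the range of $J$ form a closed affine subspace of finite
codimension. It contains $(P_u\alpha')_{u\neq v}$, so it meets $\bigoplus_{u\neq v}(\D_u\cap H_u)$.

Apply (\ref{flux}) to the pairs $(\xi,\xi')$ and $(\xi',\xi)$. Only the $v$-th term survives, and
$$
F_{C,v}(\alpha,\alpha')=F_{C,v}(\alpha',\alpha)=0 .
$$
Thus $F_{C,v}$ depends only on the orthogonal projections of its two arguments onto the
finite-dimensional space $\mathcal{N}_v$. So there is a bounded finite rank operator $\eta_{C,v}$
with
\begin{equation}\label{rep}
F_{C,v}(\xi,\xi')=\ip{\eta_{C,v}\xi}{\xi'},\qquad \xi,\xi'\in\D_v .
\end{equation}
For maximal $C$ not containing $v_0$, (\ref{e2}) follows from (\ref{flux}) and the density of $\D_C$.

{\it Step 3.}
Let $v\neq v_0$. At most one maximal clique contains both $v$ and $v_0$. If there is one, then
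(\ref{sumF}) and Step 2 show that (\ref{rep}) holds for it as well, with a bounded finite rank
operator. Now (\ref{sumF}) gives (\ref{e1}) for $v$. Since $e_{v,i}$ commutes with $\W_v$ and
preserves $\D_v$, (\ref{cycle}) gives (\ref{e3}) for $v$.

It remains to treat $v_0$. For a maximal clique $C\ni v_0$ put $C'=C\setminus\{v_0\}$ and
$$
\eta_{C,v_0}=-\sum_{v\in C'}\eta_{C,v}.
$$
Then (\ref{e2}) holds for all $C$. Summing it over $C$ and using $\sum_vK_v=0$, we obtain
(\ref{e1}) for $v_0$.

To prove (\ref{e3}) for $v_0$ we may assume $C'\neq\emptyset$. For $v\in C'$, the words in
$\W_{C',v}$ are exactly the products $ba$ with $b\in\W_{C,v}$ and $a\in\E_{v_0}$, each occurring
once. Since $A_{v_0}\subset\B_v$ preserves $\D_v$, it follows that
$$
F_{C',v}(\xi,\xi')=\sum_{a\in\E_{v_0}}\ip{\eta_{C,v}\,a\xi}{a\xi'},\qquad\xi,\xi'\in\D_v.
$$
Sum over $v\in C'$, and use (\ref{flux}) for $C'$ and the density of $\D_{C'}$. This gives
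$$
0=\sum_{a\in\E_{v_0}}a^*\eta_{C,v_0}a=\sum_i\tau(e_{v_0,i})^{-1}\,e_{v_0,i}\,\eta_{C,v_0}\,e_{v_0,i},
$$
where the second equality holds because the sum does not depend on the orthonormal basis of
$A_{v_0}$. Hence each term on the right is zero.\eop

\sect{The singular spectrum}

In this section we complete the proof of the main theorem. Let $\Bbbk\subset\C$ be the field
generated by the entries of the matrices $\alpha_{v,i}$. It is countable, and it depends only on $L$.

For any linear map $Z:H\to H$, bounded or not, the formula
$\Tr(Z\ro{\alpha}{\beta})=\ip{Z\alpha}{\beta}$ defines a linear functional
$\eta\mapsto\Tr(Z\eta)$ on the bounded finite rank operators. It satisfies
$\Tr(aZ\eta)=\Tr(Z\eta a)$ for bounded $a$.

\head{Lemma 5.1}
{\it Let $w$ be a $\lambda$-eigenvector in a representation $H$. If there are bounded finite rank
operators $\eta_{C,v}$ satisfying {\rm (\ref{e1})--(\ref{e3})}, then $\lambda$ is algebraic over
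$\Bbbk$.}
\pf
Suppose that $\lambda$ is transcendental over $\Bbbk$. Derivations extend along field extensions
in characteristic zero, so there is a derivation $D:\C\to\C$ with $D|_{\Bbbk}=0$ and $D\lambda=1$.
Applying $D$ to the coordinates in a Hamel basis of $H$, we obtain an additive map
$\nabla:H\to H$ such that
\begin{equation}\label{conn}
\nabla(c\xi)=(Dc)\xi+c\nabla\xi,\qquad c\in\C,\ \xi\in H.
\end{equation}
Apply $\nabla$ entrywise to $Lw=\lambda Ew$. Since $D$ kills the entries of the $\alpha_{v,i}$,
$$
\sum_{v,i}\big(\alpha_{v,i}\otimes[\nabla,e_{v,i}]\big)w+(L-\lambda E)\nabla w=Ew .
$$
The operator $L-\lambda E$ is self-adjoint and annihilates $w$. Taking the inner product with $w$,
we get
\begin{equation}\label{HF}
\|Ew\|^2=\sum_{v,i}\big\langle(\alpha_{v,i}\otimes[\nabla,e_{v,i}])w,\,w\big\rangle .
\end{equation}

For a nonempty clique $C$ put $\nabla_C=\sum_e e\nabla e$, where $e$ runs over the minimal
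projections of the commutative algebra generated by the $A_v$, $v\in C$. This map satisfies
(\ref{conn}) and commutes with $e_{v,i}$ for $v\in C$. Hence $Z_C=\nabla-\nabla_C$ is $\C$-linear,
and $[\nabla,e_{v,i}]=[Z_C,e_{v,i}]$ for $v\in C$. Writing $Z_v=Z_{\{v\}}$, we can restate
(\ref{HF}) as
$$
\|Ew\|^2=\sum_v\sum_j\Big(\ip{Z_v(L_vw)_j}{w_j}-\ip{Z_vw_j}{(L_vw)_j}\Big)=\sum_v\Tr(Z_vK_v).
$$
For $v\in C$ the linear map $Z_v-Z_C$ commutes with all the $e_{v,i}$. By (\ref{e3}),
$$
\Tr((Z_v-Z_C)\eta_{C,v})=\sum_i\Tr((Z_v-Z_C)\,e_{v,i}\eta_{C,v}e_{v,i})=0 .
$$
Using (\ref{e1}) and then (\ref{e2}), we conclude that
$$
\|Ew\|^2=\sum_{C\ {\rm maximal}}\Tr\Big(Z_C\sum_{v\in C}\eta_{C,v}\Big)=0,
$$
which contradicts $Ew\neq0$.\eop

\head{Theorem 5.2}
{\it Let $\Lambda$ be a finite graph in which every 4-cycle spans a clique, and let $(X_v)$ be
$\Lambda$-independent self-adjoint random variables, each with finitely many values.
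Then the law of every self-adjoint matrix of polynomials in the $X_v$ is the sum of an absolutely
continuous measure and a purely atomic measure.}
\pf
By Theorem 3.3, Theorem 4.1 and Lemma 5.1, $\mu_{\rm s}$-almost every $\lambda$ is algebraic over
$\Bbbk$. Thus $\mu_{\rm s}$ is carried by a countable set, and $\mu_{\rm sc}=0$.\eop

{\it Remark.}
Since $\tau$ is faithful, the spectral measure of $T$ in any vector of $L^2(M)^n$ is absolutely
continuous with respect to $\mu$. So the operator $T$ has no singular continuous spectrum.
\medskip

{\it Example.}
If each $X_v$ is uniformly distributed on $q_v$ points, then $\A$ is the group algebra of the graph
product of the cyclic groups $\mathbb{Z}/q_v\mathbb{Z}$, with its canonical trace. Theorem 5.2 therefore
applies to every self-adjoint matrix over the group algebra of such a group, or of any of its
subgroups. For $q_v=2$ these are the right-angled Coxeter groups whose graphs satisfy (\ref{star}).

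\sect{Surface groups}

We finally specialize to the hexagon. To control the eigenvalues we use a theorem of Linnell [Li]:
if a torsion-free group $\Gamma$ has a free normal subgroup with elementary amenable quotient, then
the kernel on $\ell^2(\Gamma)^n$ of any matrix in $M_n(\C\Gamma)$ has integer von Neumann dimension.
This applies to $\Gamma_g$, whose commutator subgroup has infinite index and is therefore free.

\head{Theorem 6.1}
{\it Let $g\geq2$ and let $T\in M_n(\C\Gamma_g)$ be self-adjoint. Then $T$, acting on
$\ell^2(\Gamma_g)^n$, has no singular continuous spectrum and at most $n$ eigenvalues. If $n=1$ and
$T$ is not a scalar, then its spectrum is purely absolutely continuous.}
\pf
Let
$$
W=\langle s_1,\ldots,s_6\mid s_i^2=1,\ s_is_{i+1}=s_{i+1}s_i,\ i\in\mathbb{Z}/6\mathbb{Z}\rangle
$$
be the group generated by the reflections in the sides of a right-angled hyperbolic hexagon.
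Reduced words in the $s_i$ are nontrivial in $W$. Hence the $s_i$ are $\Lambda$-independent with
respect to the canonical trace, where $\Lambda$ is the cycle of length six. This graph has no 4-cycles.

Define a homomorphism $W\to(\mathbb{Z}/2\mathbb{Z})^2$ by sending $s_i$ to $(1,0)$ for odd $i$ and to $(0,1)$
for even $i$. It is injective on the vertex stabilizers $\langle s_i,s_{i+1}\rangle$, and its kernel
consists of words of even length. So the kernel acts freely on the hyperbolic plane and preserves
orientation. The quotient is a closed orientable surface made of four hexagons of area $\pi$, and
hence has genus two. Every closed orientable surface of genus $g\geq2$ covers it, so $\Gamma_g$
embeds in $W$.

The inclusion $\C\Gamma_g\subset\C W$ preserves the trace, and thus the law $\mu$ of $T$.
By Theorem 5.2, $\mu_{\rm sc}=0$. By Linnell's theorem, every atom of $\mu$ has mass in
$n^{-1}\mathbb{Z}$. So there are at most $n$ atoms, and for $n=1$ an atom forces $T$ to be a scalar.\eop

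In particular, the spectral measure of every finitely supported symmetric random walk on $\Gamma_g$,
other than the constant one, has a density.

\head{Corollary 6.2}
{\it Let a discrete cocompact group of isometries of the hyperbolic plane act on a connected locally
finite graph, with finite stabilizers and finitely many orbits of vertices. Let $T$ be a self-adjoint
operator of finite range on the $\ell^2$-space of the vertices which commutes with the action.
Then the spectrum of $T$ is absolutely continuous apart from finitely many eigenvalues.
This applies to the adjacency operator of every regular tessellation $\{p,q\}$ of the hyperbolic plane.}
\pf
By Selberg's lemma, the group has a torsion-free orientation-preserving subgroup of finite index.
This subgroup is some $\Gamma_g$ with $g\geq2$, and it acts freely on the vertices with a finite
number $n$ of orbits. Choosing a vertex in each orbit turns $T$ into an $n\times n$ matrix of right
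convolutions by finitely supported functions on $\Gamma_g$. The unitary induced by
$\gamma\mapsto\gamma^{-1}$ carries it to an element of $M_n(\C\Gamma_g)$, and Theorem 6.1 applies.\eop

\begin{center}{\sc References}\end{center}
\begingroup\parindent=0pt\parskip=3pt

[An1] {\sc G.~W.~Anderson}, ``Convergence of the largest singular value of a polynomial in independent
Wigner matrices'', {\it Ann. Probab.} {\bf 41} (2013), 2103--2181.

[An2] {\sc G.~W.~Anderson}, ``Preservation of algebraicity in free probability'', arXiv:1406.6664.

[Ao] {\sc K.~Aomoto}, ``Spectral theory on a free group and algebraic curves'',
{\it J. Fac. Sci. Univ. Tokyo Sect. IA Math.} {\bf 31} (1984), 297--318.

[ABS] {\sc N.~Avni, J.~Breuer, B.~Simon}, ``Periodic Jacobi matrices on trees'',
{\it Adv. Math.} {\bf 370} (2020), 107241.

[Be] {\sc S.~T.~Belinschi}, ``The Lebesgue decomposition of the free additive convolution of two
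probability distributions'', {\it Probab. Theory Related Fields} {\bf 142} (2008), 125--150.

[BLS] {\sc C.~Bordenave, C.~Letrouit, M.~Sabri}, ``Quantum mixing on large Schreier graphs'',
arXiv:2601.14182.

[CF] {\sc M.~Caspers, P.~Fima}, ``Graph products of operator algebras'',
{\it J. Noncommut. Geom.} {\bf 11} (2017), 367--411.

[CS] {\sc I.~Charlesworth, D.~Shlyakhtenko}, ``Free entropy dimension and regularity of non-commutative
polynomials'', {\it J. Funct. Anal.} {\bf 271} (2016), 2274--2292.

[D] {\sc J.~Dixmier}, {\it $C^*$-Algebras}, North-Holland, 1977.

[L1] {\sc R.~Lenczewski}, ``Unification of independence in quantum probability'',
{\it Infin. Dimens. Anal. Quantum Probab. Relat. Top.} {\bf 1} (1998), 383--405.

[L2] {\sc R.~Lenczewski}, ``Reduction of free independence to tensor independence'', arXiv:math/0210358.

[Li] {\sc P.~A.~Linnell}, ``Division rings and group von Neumann algebras'',
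{\it Forum Math.} {\bf 5} (1993), 561--576.

[MSY] {\sc T.~Mai, R.~Speicher, S.~Yin}, ``The free field: realization via unbounded operators and
Atiyah property'', arXiv:1905.08187.

[M] {\sc W.~M{\l}otkowski}, ``$\Lambda$-free probability'',
{\it Infin. Dimens. Anal. Quantum Probab. Relat. Top.} {\bf 7} (2004), 27--41.

[O] {\sc N.~Ozawa}, ``A remark on amenable von Neumann subalgebras in a tracial free product'',
{\it Proc. Japan Acad. Ser. A} {\bf 91} (2015), 104.

[P] {\sc C.~R.~Putnam}, {\it Commutation Properties of Hilbert Space Operators and Related Topics},
Springer-Verlag, 1967.

[SS] {\sc D.~Shlyakhtenko, P.~Skoufranis}, ``Freely independent random variables with non-atomic
distributions'', {\it Trans. Amer. Math. Soc.} {\bf 367} (2015), 6267--6291.

[SW] {\sc R.~Speicher, J.~Wysocza\'nski}, ``Mixtures of classical and free independence'',
{\it Arch. Math.} {\bf 107} (2016), 445--453.

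[W] {\sc W.~Woess}, ``Context-free languages and random walks on groups'',
{\it Discrete Math.} {\bf 67} (1987), 81--87.

\endgroup
\end{document}
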